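\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\A}{{\mathbb A}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cX}{{\mathcal X}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\begin{document}

\begin{center}
\large\bf Automorphisms of the complements to smooth divisors\\
of degree at least three on projective varieties
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{0.3cm}

\begin{quote}\small
Let $X$ be an arbitrary normal complex projective variety of
dimension at least two, $H$ an ample base point free divisor and
$Y\in|dH|$ a non-singular divisor, $d\geqslant 3$. We prove that
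every automorphism of the affine variety $X\setminus Y$ extends to
$X$, that the group $\Aut(X\setminus Y)$ is finite, and that $Y$
contains no $H$-polar cylinders. The proof rests on a specialization
formula for the number of affine lines through the generic point,
which gives a necessary condition for the existence of non-extendable
isomorphisms for all non-singular ample divisors.

Bibliography: 12 titles.
\end{quote}\vspace{0.3cm}

{\bf 1. Statement of the main result.} All fields have characteristic
zero. A {\it pair} $(X,Y)$ consists of a geometrically irreducible
normal projective variety $X$ of dimension at least 2 and a
non-singular ample Cartier divisor $Y\subset X$. Thus $Y$ is
irreducible, $X$ is non-singular along $Y$, and $X\setminus Y$ is
affine. As in \cite{P}, an isomorphism
$X\setminus Y\to X'\setminus Y'$ is called {\it trivial} if it extends
to an isomorphism $X\to X'$.

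{\bf Theorem 1.} {\it Let $(X,Y)$ be a pair over $\CC$ such that
\begin{equation}\label{deg}
Y\sim d_1H_1+\dots+d_rH_r,\qquad d_1,\dots,d_r\geqslant 3,
\end{equation}
where the $H_i$ are base point free Cartier divisors. Then for any
pair $(X',Y')$ every isomorphism $X\setminus Y\to X'\setminus Y'$ is
trivial. The group $\Aut(X\setminus Y)$ coincides with the stabilizer
$\Aut(X)_Y$ and is finite.}

The principal case is $r=1$. Nothing more is assumed about $X$, and $Y$
need not be general. The bound 3 is sharp: the complements to a
hyperplane and to a quadric in $\PP^n$ have non-trivial automorphisms.
So do the complements to singular cubic surfaces, so the smoothness of
$Y$ cannot be dropped; see \cite{BPS} for these examples.

Let $A$ be an ample divisor on $Y$. An {\it $A$-polar cylinder} is a
non-empty open subset $Y\setminus\{g=0\}$, where $g\in H^0(Y,jA)$,
$j>0$, which is isomorphic to a product $Z\times\A^1$. We will see
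that a non-trivial isomorphism produces a $Y|_Y$-polar cylinder in
$Y$. For that reason Theorem 1 reduces to the following fact.

{\bf Theorem 2.} {\it Under the assumptions of Theorem 1 the variety
$Y$ contains no $(a_1H_1+\dots+a_rH_r)|_Y$-polar cylinders, for any
positive integers $a_i$.}

Say that an affine variety $U$ over a field $K$ is {\it coprimely
uniruled} if for every prime $\ell$ there are a finite extension
$E\supset K(U)$ of degree prime to $\ell$ and a non-constant morphism
$\A^1_E\to U_E$ sending $0$ to the generic point of $U$. Our method
also gives a result in which there is no restriction on the class of
$Y$.

{\bf Theorem 3.} {\it Let $(X,Y)$ be a pair over a field $K$. If $Y$
contains a $Y|_Y$-polar cylinder, in particular if there is a
non-trivial isomorphism $X\setminus Y\to X'\setminus Y'$ for some pair
$(X',Y')$, then $X\setminus Y$ is coprimely uniruled.}

Here is the plan. In Sec. 2 we recall earlier work, construct the
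cylinder and give examples. Sec. 3--5 contain the main argument: a
cylinder in the special fibre of a family of affine varieties with
constant boundary makes the generic fibre coprimely uniruled. The
relevant numbers of curves are defined in Sec. 3, the specialization
formula is proved in Sec. 4, and in Sec. 5 we show that this formula is
triangular. In Sec. 6 we apply this to deformations of the cone over
$Y$ and obtain Theorems 2 and 3. Theorem 1 is completed in Sec. 7.
\vspace{0.3cm}

{\bf 2. Affine complements and cylinders.} The problem of describing
the isomorphisms of complements to ample divisors is discussed by
Pukhlikov in \cite{P}. He observes that a non-trivial isomorphism
forces $Y$ to be birationally ruled, which settles the problem whenever
$Y$ is known not to be ruled. He also solves it for a class of rational
hypersurfaces in $\PP^n$ of degree at least $n+1$ with one singular
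point. (Singular divisors are not treated in the present paper.)
Cheltsov, Dubouloz and Park \cite{CDP} proved triviality for log Fano
pairs of Picard rank one whose boundary has $\alpha$-invariant at least
1. Neither approach applies to a complex non-singular cubic surface in
$\PP^3$. That case is Gizatullin's conjecture \cite[Sec. 2]{P}, listed
as open in \cite{BPS}.

Kishimoto, Prokhorov and Zaidenberg \cite{KPZ1} showed that polar
cylinders correspond to actions of the additive group on the affine
cone. Non-singular del Pezzo surfaces of degree at most 3 have no
anticanonical polar cylinders \cite{KPZ2,CPW}. In higher dimensions the
main obstructions have again been non-ruledness and the
$\alpha$-invariant, see the survey \cite{CPPZ}.

The next claim links the two subjects. The idea of passing to the
leading part of a coordinate vector field was used for automorphisms of
$\A^n$ by Bonnet and V\'en\'ereau \cite{BV}; the last step follows
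\cite{KPZ1}.

{\bf Proposition 1.} {\it Let $(X,Y)$ and $(X',Y')$ be pairs over a
field $K$. If there is a non-trivial isomorphism
$X\setminus Y\to X'\setminus Y'$, then $Y$ contains a $Y|_Y$-polar
cylinder.}

{\bf Proof.} Identify both complements with $\Spec A$ and set
$v=\ord_Y$. By normality, $H^0(X,jY)=\{a\in A\mid v(a)\geqslant -j\}$,
so that $v$ determines $X$. Hence $v\neq\ord_{Y'}$, and the centre of
$v$ on $X'$ is a proper subvariety of $Y'$. Choose an affine
neighbourhood $\Spec B\subset X'$ of its generic point with \'etale
coordinates $u_1,u_2,\dots$, such that $Y'=\{u_1=0\}$ and $v(u_2)>0$.
As $Y'$ is ample, we may assume that this neighbourhood is the
non-vanishing locus of a section $a_0\in H^0(X',jY')\subset A$, $j>0$.
Then
$$
B[1/u_1]=A[1/a_0],
$$
and $v(a_0)<0$, because the function $a_0$ is not constant.

Set $\partial=\partial/\partial u_2$ and let $c$ be the minimum of
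$v(\partial a)-v(a)$ over $a\in K(X)^*$. It is finite, since $\partial$
has a pole of finite order along $Y$, and $c\leqslant -v(u_2)<0$. So
$\partial$ induces a non-zero derivation $\delta$ of degree $c$ of the
graded ring $\gr_vK(X)$. The subring $\gr_vB$ is preserved by $\delta$
and has no elements of negative degree, hence $\delta$ is locally
nilpotent on it. Denote initial forms by a bar. Since
$\delta\bar u_1=0$, we get a non-zero homogeneous locally nilpotent
derivation of the ring
$$
(\gr_vB)[1/\bar u_1]=(\gr_vA)[1/\bar a_0]=R[1/\bar a_0],\qquad
R=\bigoplus_{j\geqslant 0}H^0(Y,jY|_Y).
$$
The second equality holds because, by Serre vanishing, $\gr_vA$
contains all but finitely many graded pieces of $R$.

Take a homogeneous element $s$ with $\delta s\neq 0=\delta^2s$. The
kernel of $\delta$ contains the units $\bar a_0^{\pm1}$, so the degrees
occurring in it form a non-zero group. Let $\varepsilon$ be a
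homogeneous element of the kernel whose degree generates that group.
Inverting $\delta s$ and $\varepsilon$, we obtain a ring $R[1/g]$, where
$g\in R$ is homogeneous and non-constant. In this ring $s/\delta s$ is
a slice for $\delta$, so that $R[1/g]=C[\varepsilon^{\pm1},s]$, where
$C$ is the degree zero part of the kernel. The degree zero part of
$R[1/g]$ is therefore a polynomial ring over $C$ in one monomial
$\varepsilon^is^j$, and $Y\setminus\{g=0\}\cong\Spec C\times\A^1$.
Q.E.D.

{\bf Example 1.} Theorem 1 applies to all non-singular divisors of
class $\sum d_i\varpi_i$, $d_i\geqslant 3$, on a flag variety $G/P$ of
dimension at least 2, where the $\varpi_i$ are the fundamental
generators of the Picard group. This includes Grassmannians and
products of projective spaces. It also applies to all non-singular
members of $|dH|$, $d\geqslant 3$, for any ample Cartier divisor $H$ on
a projective toric variety of dimension at least 2.

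{\bf Example 2.} Let $X$ be non-singular, $\dim X\geqslant 4$, and
$\Pic X={\mathbb Z}H$ with $H$ base point free. By the Lefschetz
theorem every affine open subset $Z\times\A^1$ of a non-singular
$Y\in|dH|$ is a polar cylinder. So for $d\geqslant 3$ there are no such
subsets at all. Rational cubic fourfolds then give a negative answer to
the question of \cite{CPPZ} whether every non-singular rational Fano
variety contains a cylinder.

{\bf Example 3.} For $X=\PP^3$, $d=3$ we obtain Gizatullin's
conjecture; here Proposition 1 and \cite{CPW} are already sufficient.
The conclusion of Proposition 1 involves only $Y$ and its normal
bundle. Together with Theorem 2 it therefore covers the affine
hypersurfaces of degree at least 3 and dimension at least 2 with a
non-singular section at infinity, including Conjecture 1.1 of
\cite{CDP}. Together with \cite{KPZ2} it gives Dubouloz's conjecture
\cite[Sec. 2]{P} on the complement to the non-singular preimage of a
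plane in a quartic double solid.

{\bf Example 4.} Let $(X,Y)$ be a real pair with $X$ non-singular, and
assume that some connected component of $X({\mathbb R})$ does not meet
$Y$. That component is compact, so it contains no non-constant real
polynomial curves. On the other hand, its general point lifts to a real
point of any generically finite cover of odd degree. By Theorem 3 with
$\ell=2$, all real automorphisms of $X\setminus Y$ are trivial.
\vspace{0.3cm}

{\bf 3. Affine lines through the generic point.} Let $K$ be a field and
$\overline\cX\subset\PP^n\times\A^1$ an integral closed subscheme over
$K$, dominating $\A^1=\Spec K[t]$. Set
$$
\cX=\overline\cX\cap(\A^n\times\A^1)=\Spec\cA,\qquad
\cD=\overline\cX\setminus\cX.
$$
Let $U$ be the generic fibre of $\cX$, a variety of dimension $N$ over
$K(t)$, and $\cF$ its function field.

{\bf Theorem 4.} {\it Assume that the following conditions hold.

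{\rm (i)} For some $g\in\cA$ the scheme $\{t=0,\ g\neq 0\}\subset\cX$
is isomorphic to $Z\times\A^1$, where $Z$ is non-singular and
irreducible. Denote its generic point by $\eta$.

{\rm (ii)} There is an open set $W\subset\PP^n$ such that
$\cD\cap(W\times\A^1)=D\times\A^1$ for some subset $D\subset W$. Along
$D\times\{0\}$ the variety $\overline\cX$ is non-singular and
$\cD_{\rm red}+{\rm div}(t)$ is a reduced divisor with simple normal
crossings.

{\rm (iii)} For any field $L\supset K$, every $K$-morphism
$\A^1_L\to\cX$ that sends the generic point to $\eta$ has its limit at
infinity in $W\times\{0\}$.

Then $U$ is coprimely uniruled.}

Note that the affine part of the special fibre may have arbitrary
singularities along $\{g=0\}$. We prove the theorem by counting curves
with a prescribed behaviour at infinity. Naive counts of rational
curves through a general point, with conditions on the boundary, are
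used for log Calabi-Yau varieties by Keel and Yu \cite{KY}. The
divisibility of the degrees of unirulings was studied by means of
degenerations by Koll\'ar \cite{Kol}.

A valuation of a function field of transcendence degree $N$ is
{\it divisorial} if it is non-trivial, takes values in $\mathbb Z$, is
trivial on the ground field, and has residue field of transcendence
degree $N-1$. We do not require it to be surjective. A {\it frame} of
such a valuation is a collection $z_1,\dots,z_N$, where $z_1$ has
non-zero value and $z_2,\dots,z_N$ are units with algebraically
independent residues. The forms $dz_i/z_i$ are then a basis of the
module of logarithmic 1-forms over the valuation ring.

Let $\Omega\supset\cF$ be an algebraically closed field and
$\xi\in U(\Omega)$ the generic point. Consider a non-constant morphism
$y$ from $\Spec\Omega[S]$ to the non-singular locus of $U_\Omega$,
together with a point $\beta\in\Omega$ such that $y(\beta)=\xi$. It
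gives an embedding $y^*\colon\cF\to\Omega(S)$. Assume that
$w=-\deg_S\circ\, y^*$ is a divisorial valuation of $\cF/K(t)$, with a
frame $z_1,\dots,z_N$. Extend $y^*T_U$ to a vector bundle $\cT_y$ on
$\PP^1_\Omega$, taking the basis dual to $dz_1/z_1,\dots,dz_N/z_N$ as a
basis at infinity. This does not depend on the frame.

We call $(y,\beta)$, considered up to affine changes of $S$, a
{\it simple curve of type $w$} if $\deg\cT_y=1$.

Every $K(t)$-derivation $\partial$ of $\Omega$, applied to the
coefficients of $y$, gives a global section $\partial y$ of $\cT_y$.
Indeed, $\partial p/p$ is regular at infinity for any
$p\in\Omega(S)^*$. For the same reason $S\partial_Sy$ is a global
section, and $\partial_Sy$ is a non-zero section vanishing at infinity.

{\bf Proposition 2.} {\it {\rm (i)} For a simple curve there is a
smallest algebraically closed field $\Lambda$,
$K(t)\subset\Lambda\subset\Omega$, over which some parametrization $y$
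is defined. It has transcendence degree $N-1$ over $K(t)$, and for such
a parametrization $\beta$ is transcendental over $\Lambda$. Two
parametrizations defined over the same algebraically closed field
differ by a substitution defined over that field.

{\rm (ii)} The simple curves of type $w$ are defined over the algebraic
closure of $\cF$, and their number $\mu(w)$ is finite. If $\mu(w)$ is
prime to $\ell$, then one of them has a parametrization with $\beta=0$
over an extension of $\cF$ of degree prime to $\ell$.}

{\bf Proof.} The section $\partial y+\partial(\beta)\partial_Sy$ takes
the value $\partial\xi$ at $\beta$, and these vectors span $T_\xi U$.
So $\cT_y$ is generically generated by global sections. Since its
degree is 1,
$$
\cT_y\cong\cO(1)\oplus\cO^{N-1},\qquad h^0(\cT_y)=N+1.
$$
In particular, $\partial_Sy$ has no zeros on $\A^1$.

Choose $a\in\cA$ with $k=\deg y^*a>0$, and make an affine change of $S$
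so that $y^*a$ is monic and its coefficient at $S^{k-1}$ is zero. This
can be done over any algebraically closed field of definition, and the
new parameter is unique up to a $k$-th root of unity. This gives the
last claim of (i). It also shows that the smallest field $\Lambda$
exists: it is the algebraic closure of the field generated over $K(t)$
by the coefficients of this normal form.

To a section $\theta$ of $\cT_y$ assign the coefficients of $\theta(a)$
at $S^k$ and $S^{k-1}$. This linear map to $\Omega^2$ is surjective, as
the sections $S\partial_Sy$ and $\partial_Sy$ show, and it kills every
$\partial y$. So the sections $\partial y$ span a space of dimension at
most $N-1$. That dimension is the transcendence degree of $\Lambda$
over $K(t)$. Since $\cF\subset\Lambda(\beta)$, it is exactly $N-1$, the
element $\beta$ is transcendental over $\Lambda$, and $\Lambda(\beta)$
is algebraic over $\cF$.

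Now parametrize each curve so that $\beta=0$ and the first non-zero
coordinate of the vector $\partial_Sy(0)$ in $\A^n$ is 1. This
parametrization is unique and algebraic over $\cF$. To see finiteness,
fix a frame $z_*$ of $w$ and use it to define $\cT_y$ for all
non-constant $y$ through $\xi$, whatever their type. Then
$-\deg\cT_y$ is the degree of the pull-back to $\A^1$ of the divisor of
the form $\bigwedge dz_i/z_i$. Hence the normalized curves of bounded
degree with $\deg\cT_y=1$ form a constructible set over $\cF$. The
argument above applies to all its points, for every $\Omega$, and shows
that they are algebraic over $\cF$. So this set is finite. The degree
of a curve of type $w$ is determined by $w$, whence $\mu(w)<\infty$.

Finally, the absolute Galois group of $\cF$ permutes the simple curves
of type $w$. If $\ell\nmid\mu(w)$, some orbit has cardinality prime to
$\ell$. Q.E.D.

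{\bf Remark 1.} Let $y$ be of divisorial type and defined over a
subfield of $\Omega$ with $K(t)$-derivations
$\partial_1,\dots,\partial_{N-1}$, such that
$$
\partial_1y\wedge\dots\wedge\partial_{N-1}y\wedge\partial_Sy\neq 0.
$$
This section of $\det\cT_y$ vanishes at infinity. Therefore the curve
is simple if and only if that zero has order one and there are no zeros
on $\A^1$.\vspace{0.3cm}

{\bf 4. The specialization formula.} Let $F$ be the residue field of
$\eta$. The local ring of $\cX$ at $\eta$ is a discrete valuation ring
with uniformizer $t$; identify its completion with $F[[t]]$ as a
$K[t]$-algebra. From now on $\Omega$ is the field of Puiseux series in
$t$ over the algebraic closure $\overline F$, and we regard $\xi$ as
the embedding $\cA\to F[[t]]\subset\Omega$. We write $\tau=t^{1/\nu}$.
The integer $\nu$ may always be replaced by a multiple, and objects
that become equal, or equivalent, after such a replacement are
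identified.

A {\it limit curve} is a subring $B=L[s]\subset\overline F$ containing
the image of $\cA$, where $L\supset K$ is an algebraically closed field
of transcendence degree $N-1$ and $s\notin L$. Let $x\colon\cA\to B$ be
the corresponding map. The {\it type} of $B$ is the restriction of
$-\deg_s$ to $F$. It is a divisorial valuation of $F/K$, since $L(s)$
is algebraic over $F$.

Let $\partial_1,\dots,\partial_{N-1}$ be a basis of the $K$-derivations
of $L$, extended by $\partial_is=0$, and let
$\partial_N=\partial/\partial s$. We extend these derivations to formal
series by continuity, with $\partial_i\tau=0$. Let
$\mathfrak j\subset\cA$ be the ideal of the non-smooth locus of
$\cX\to\A^1$. For a homomorphism $\varphi$ from $\cA$ to a ring on
which the $\partial_i$ act, denote by $J(\varphi)$ the ideal generated
by all products
$$
\varphi(a)\det\big(\partial_i\varphi(b_j)\big),\qquad
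a\in\mathfrak j,\quad b_1,\dots,b_N\in\cA.
$$
The ideal $J(x)\subset B$ is non-zero. Let $\Sigma\subset\PP^1(L)$ be
the finite set consisting of its zeros and $\infty$.

If $J(x)$ generates the unit ideal in a $B$-algebra $R$, then
$\Omega^1_{\cA/K[t]}\otimes R$ is free, with the dual basis
$\partial_i\circ x$. This gives the following fact.

\begin{quote}
$(*)$ If two $K[t]$-homomorphisms $\cA\to R[[\tau]]$ reduce to $x$
modulo $\tau$ and agree modulo $\tau^j$, $j\geqslant1$, then their
difference modulo $\tau^{j+1}$ is $\tau^j\theta\circ x$ for a unique
$\theta\in\bigoplus R\,\partial_i$.
\end{quote}

For $p\in\Sigma$ let $\sigma$ be the local parameter $s-p$ or $1/s$,
and set $T_p=L[[\sigma,\tau]]$. A {\it local lift} of $B$ at $p$ is a
$K[t]$-homomorphism
$$
\varphi\colon\cA\to T_p\quad(p\neq\infty),\qquad
\varphi\colon\cA\to T_\infty[1/\sigma]\quad(p=\infty),
$$
that reduces to $x$ modulo $\tau$. It is injective, because its kernel
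is strictly contained in the height one prime $\ker x$. For $p=\infty$
the valuation $\ord_\sigma\circ\,\varphi$ of $\cF$ is called the
{\it generic type} of $\varphi$. The lift is {\it admissible} if

(A1) the ideal $J(\varphi)$ contains a power of $\tau$;

(A2) in the case $p=\infty$, the generic type is divisorial, and for
its frame $z_*$ the Jacobian of $\log\varphi(z_1),\dots,
\log\varphi(z_N)$ with respect to
$\partial_1,\dots,\partial_{N-1},s\partial_N$ is a unit of the
localization $(T_\infty)_{(\sigma)}$.

Let $\Gamma_p$ be the group of $K[\tau]$-automorphisms of $T_p$ that
are identical modulo $\tau$ and, for $p=\infty$, preserve the ideal
$(\sigma)$. Local lifts are {\it equivalent} if they differ by an
element of $\Gamma_p$. This relation preserves admissibility. Indeed,
for $p\neq\infty$ the $\partial_i$ form a basis of all
$K[\tau]$-derivations of $T_p$, and for $p=\infty$ the derivations in
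(A2) form a basis of those that preserve $(\sigma)$.

Let $c_p(B)$ be the number of classes of admissible lifts at
$p\neq\infty$. For a valuation $v$ of $F$ set
$$
m(v)=\sum_{B\text{ of type }v}\ \
\prod_{p\in\Sigma\setminus\{\infty\}}c_p(B).
$$
For $B$ of type $v$ let $n(v,w)$ be the number of classes of admissible
lifts at $\infty$ of generic type $w$. For the moment all these numbers
are cardinals.

The number $n(v,w)$ does not depend on $B$. Indeed, it is defined in
terms of the extension of valued fields $F\subset L((\sigma))$ alone.
The field $L$ is an algebraic closure of the residue field of $v$. So
$L((\sigma))$ is obtained from the completed maximal unramified
extension of the completion of $F$ by adjoining a root of a uniformizer
of order $[{\mathbb Z}:v(F^*)]$. Up to an isomorphism over $F$, it is
determined by $v$.

{\bf Proposition 3.} {\it For every divisorial valuation $w$ of
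$\cF/K(t)$ we have
\begin{equation}\label{spec}
\mu(w)=\sum_v n(v,w)\,m(v),
\end{equation}
where $v$ runs through the types of limit curves.}

{\bf Proof.} A {\it global lift} of $B$ is a $K[t]$-homomorphism
$\varphi\colon\cA\to L[[\tau]][s]$ reducing to $x$. It induces local
lifts at all $p\in\Sigma$, and we call it admissible if they all are.
Global lifts are considered up to the group $\Gamma$ of
$K[\tau]$-automorphisms of $L[[\tau]][s]$ that are identical modulo
$\tau$, preserve $L[[\tau]]$ and preserve the degree in $s$. The
formula follows from two bijections.

{\it Step 1. Simple curves of type $w$ correspond bijectively to limit
curves equipped with a class of admissible global lifts of generic type
$w$.}

Let $\varphi$ be a global lift. Since $L(s)$ is separable algebraic
over $F$, there is a unique $K[\tau]$-homomorphism
$$
\varepsilon\colon L(s)[[\tau]]\to\overline F[[\tau]]
$$
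that is the inclusion modulo $\tau$ and satisfies
$\varepsilon\circ\varphi=\xi$; it is constructed order by order using
$(*)$. Apply $\varepsilon$ to the coefficients of the polynomials
$\varphi(a)$ and set $\beta=\varepsilon(s)$. We get a curve $(y,\beta)$
through $\xi$, which depends only on the class of $\varphi$.

By Remark 1, this curve is simple if and only if (A2) holds and
$J(\varphi)$ generates the unit ideal in $L((\tau))[s]$. The latter
condition clearly implies (A1) at every $p\in\Sigma$. Conversely,
suppose that $J(\varphi)$ has a zero in the field of Puiseux series
over $L$. Its reduction is a point $p\in\Sigma$. Evaluation at that
zero extends to $T_p$, or to $T_\infty[1/\sigma]$, and kills
$J(\varphi)$ but not $\tau$. So (A1) fails at $p$. Thus the curve is
simple exactly when $\varphi$ is admissible.

Now let $(y,\beta)$ be a simple curve, parametrized over the field
$\Lambda$ of Proposition 2. The residue field $L\subset\overline F$ of
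$\Lambda$ is algebraically closed, of transcendence degree at most
$N-1$ over $K$. The residue field of $\Lambda(\beta)$ contains $F$, so
it is larger than $L$. Every polynomial over $\Lambda$ splits into
linear factors, and $\Lambda$ has the same value group as $\Omega$.
Hence, after an affine change over $\Lambda$, the element $\beta$ is
integral with residue $s\notin L$. The valuation of a polynomial in
$\beta$ over $\Lambda$ is then the minimum of the valuations of its
coefficients. Therefore the polynomials $y^*a$, $a\in\cA$, have
integral coefficients, and $B=L[s]$ is a limit curve.

Lifting a transcendence basis and using Hensel's lemma, we lift $L$ to
a subfield of $\Lambda\cap\overline F[[\tau]]$ containing $K$. Together
with $s\mapsto\beta$ this defines an embedding
$\varepsilon\colon L(s)[[\tau]]\to\overline F[[\tau]]$. Every element
of $\Lambda\cap\overline F[[\tau]]$ expands in powers of $\tau$ with
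coefficients in $\varepsilon(L)$. So $\xi=\varepsilon\circ\varphi$ for
a global lift $\varphi$, and this lift gives the curve $(y,\beta)$.

Suppose that $B'=L'[s']$, $\varphi'$ and $\varepsilon'$ give the same
curve. The image under $\varepsilon'$ of the Puiseux field over $L'$ is
an algebraically closed field of definition, so it contains $\Lambda$.
Hence $L'\supset L$, and $L'=L$ by transcendence degree. The map
$\varepsilon'^{-1}\varepsilon$ is thus defined on $L$, and it extends
to an automorphism of $L[[\tau]]$, identical modulo $\tau$. By
Proposition 2 (i), $\varepsilon(s)=\varepsilon'(\alpha s'+\alpha')$
with $\alpha,\alpha'\in L((\tau))$. As both residues $s,s'$ are
transcendental over $L$, the series $\alpha$ is a unit and $\alpha'$ is
integral. So $B'=B$, and $\varepsilon'^{-1}\varepsilon$ is an element
of $\Gamma$ taking $\varphi$ to $\varphi'$.

{\it Step 2. For a fixed $B$, the classes of global lifts correspond
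bijectively to the collections of classes of local lifts at the points
$p\in\Sigma$.}

Let $R$ be the ring of functions on $\PP^1_L\setminus\Sigma$, and let
$\Theta\cong\cO^{N-1}\oplus\cO(1)$ be the sheaf on $\PP^1_L$ generated
by $\partial_1,\dots,\partial_N$ and $s\partial_N$. For $j\geqslant 1$
the automorphism $\exp(\tau^j\theta)$ lies in $\Gamma_p$ if $\theta$ is
in the completed stalk $\widehat\Theta_p$, and in $\Gamma$ if $\theta$
is a global section.

Let local lifts $\varphi_p$ be given. By smoothness, $x$ lifts to some
$K[t]$-homomorphism $\varphi\colon\cA\to R[[\tau]]$. Assume that
$\varphi\equiv\varphi_p$ modulo $\tau^j$ in $L((\sigma))[[\tau]]$ for
all $p\in\Sigma$. By $(*)$, the differences $\varphi_p-\varphi$ in the
next order are given by meromorphic formal sections of $\Theta$. Since
$H^1(\PP^1_L,\Theta)=0$, they can be written as $\theta-\theta_p$ with
$\theta\in\bigoplus R\,\partial_i$ and $\theta_p\in\widehat\Theta_p$.
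Replacing $\varphi$ by $\exp(\tau^j\theta)\varphi$ and $\varphi_p$ by
$\exp(\tau^j\theta_p)\varphi_p$, we get agreement modulo $\tau^{j+1}$.
In the limit $\varphi=\gamma_p\varphi_p$ with $\gamma_p\in\Gamma_p$.
The coefficients of each series $\varphi(a)$ then have no finite poles,
and their poles at infinity are bounded. So $\varphi$ is a global lift.

Finally, let $\varphi,\varphi'$ be global lifts with
$\varphi'=\gamma_p\varphi$, $\gamma_p\in\Gamma_p$, for all
$p\in\Sigma$. Assume that every $\gamma_p$ is identical modulo
$\tau^j$. Then $\gamma_p\equiv 1+\tau^j\theta_p$ modulo $\tau^{j+1}$,
with $\theta_p\in\widehat\Theta_p$. By $(*)$, all $\theta_p$ are
expansions of one element $\theta\in\bigoplus R\,\partial_i$, which is
therefore a global section of $\Theta$. Replace $\varphi$ by
$\exp(\tau^j\theta)\varphi$ and $\gamma_p$ by
$\gamma_p\exp(-\tau^j\theta)$. In the limit we obtain an element of
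$\Gamma$ taking $\varphi$ to $\varphi'$. Q.E.D.\vspace{0.3cm}

{\bf 5. Lifting a valuation to the generic fibre.} Let $a_1,\dots,a_n$
be the coordinates on $\A^n$. For a limit curve of type $v$ set
$e(v)=\max_i\deg_sx(a_i)>0$, and let $(\zeta(v),0)$ be the centre of
$v$ on $\overline\cX$. By the condition (iii) of Theorem 4 we have
$\zeta(v)\in D$. We write $v'\prec v$ if
$$
\big(e(v'),\ \dim\overline{\zeta(v')}\big)<
\big(e(v),\ \dim\overline{\zeta(v)}\big)
$$
in the lexicographic order.

{\bf Proposition 4.} {\it For every type $v$ of a limit curve there is
a divisorial valuation $w$ of $\cF/K(t)$ such that $n(v,w)=1$, and
$n(v',w)=0$ unless $v'=v$ or $v'\prec v$.}

{\bf Proof.} {\it Construction of $w$.} Set $\zeta=\zeta(v)$ and
$e=e(v)$, and let $\kappa$ be the residue field of $\zeta$. Let $\cO$
be the local ring of $\overline\cX$ at $(\zeta,0)$ and
$\mathfrak p\subset\cO$ the ideal of the subvariety
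$\overline\zeta\times\A^1\subset\cD$. Both $\cO$ and
$\cO/\mathfrak p=\kappa[t]_{(t)}$ are regular. By the condition (ii),
we can choose minimal generators $u_1,\dots,u_c$ of $\mathfrak p$ that
include the equations of all components of $\cD$ through $(\zeta,0)$.
Let $u_{c+1},\dots,u_N\in\cO$ lift a transcendence basis of $\kappa/K$.
Then $(u_*,t)$ are \'etale coordinates, and the $\mathfrak p$-adic
completion of $\cO$ is
$$
\widehat\cO=\kappa[t]_{(t)}[[u_1,\dots,u_c]],
$$
where $\kappa$ is lifted so as to contain $K(u_{c+1},\dots,u_N)$. For a
suitable $i$ the function $a_0=1/a_i$ is a local equation of the
hyperplane at infinity. It is a unit times a monomial in
$u_1,\dots,u_c$, and $\cA\subset\cO[1/a_0]$. We regard $K(u_*)$ as a
subfield of both $F$ and $\cF$.

Consider any limit curve $B$ with the centre $\zeta$, and write
$T=T_\infty$. Its branch at infinity gives a homomorphism from
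$\kappa[[u_1,\dots,u_c]]$, the completion of $\cO/t\cO$, to
$L[[\sigma]]$. Extend it continuously and $K[t]$-linearly to
$$
\varphi_B\colon\widehat\cO\to T.
$$
As the coordinates are \'etale, the restriction of $\varphi_B$ to $\cO$
is the only $K[t]$-homomorphism $\cO\to T$ lifting the branch for which
the images of the $u_i$ do not depend on $\tau$. The series
$\varphi_B(a_0)$ is a unit times a power of $\sigma$, so $\varphi_B$
defines a local lift at infinity. We call it the {\it constant lift}.

The constant lift is admissible. The ideal $J(\varphi_B)$ is generated
by the Jacobian of the $u_i$, a non-zero element of $L((\sigma))$, and
this gives (A1). Next, choose a frame $z_*$ of the type of $B$ inside
$K(u_*)$. The series $\varphi_B(z_i)$ do not depend on $\tau$, so $z_*$
is also a frame of the generic type. Modulo $\sigma$ the Jacobian in
(A2) equals
$$
\pm\ord_\sigma\varphi_B(z_1)\cdot
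\det(\partial_i\bar z_j/\bar z_j)_{i<N,\ j>1}\neq 0,
$$
where $\bar z_j\in L$ are the residues.

Fix $B$ of type $v$ and such a frame $z_*$. Let $w$ be the generic type
of $\varphi_B$. Its centre is $\mathfrak p$, and
$\max_i(-w(a_i))=w(a_0)=e$.

{\it Other lifts of generic type $w$.} Let $B'$ be a limit curve of
type $v'$, and $\varphi\colon\cA\to T[1/\sigma]$ its admissible lift at
infinity of generic type $w$. Then $\sigma^e\varphi(a_i)\in T$ for all
$i$, whence $e(v')\leqslant e$. In the case of equality one of these
series is a unit, and $\varphi$ extends to a morphism
$\Spec T\to\overline\cX$. It takes the prime $(\sigma)$ to the generic
point of $\overline\zeta\times\A^1$, so that
$\zeta(v')\in\overline\zeta$. Thus either $v'\prec v$, or
$\zeta(v')=\zeta$ and $\varphi$ comes from a local homomorphism
$\cO\to T$. We show that in the second case $\varphi$ is equivalent to
$\varphi_{B'}$ and $v'=v$. This will prove the proposition.

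The ideal $J(\varphi)$ is generated by the Jacobian $\Delta\in T$ of
the series $\varphi(u_i)$ with respect to
$\partial_1,\dots,\partial_{N-1},s\partial_N$. It is not divisible by
$\tau$. Since $T$ is factorial, (A1) implies that $\Delta$ is a unit
times a power of $\sigma$. So there is a unique combination $\theta$ of
these $N$ derivations, with coefficients in $T[1/\sigma]$, such that
$$
\frac{\partial}{\partial\tau}\varphi(u_i)=\theta\,\varphi(u_i),
\qquad i=1,\dots,N.
$$
The same equality holds for all elements of $K(u_*)$, in particular for
the $z_i$. The logarithmic derivatives of $\varphi(z_i)$ in $\tau$ lie
in $T_{(\sigma)}$. By (A2), so do the coefficients of $\theta$. Hence
they lie in $T[1/\sigma]\cap T_{(\sigma)}=T$.

We now integrate $\theta$, as in Moser's trick. The derivation
$\nabla=\partial/\partial\tau-\theta$ of $T$ preserves $(\sigma)$, kills
every $\varphi(u_i)$, and $\nabla\tau=1$. The formula
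$$
\gamma(b)=\sum_{j\geqslant 0}\frac{\tau^j}{j!}\,(\nabla^jb)|_{\tau=0}
$$
defines an element $\gamma\in\Gamma_\infty$, and the series
$\gamma\varphi(u_i)$ do not depend on $\tau$. Therefore
$\gamma\varphi=\varphi_{B'}$.

It follows that $\ord_\sigma\circ\,\varphi_B$ and
$\ord_\sigma\circ\,\varphi_{B'}$ agree on $\cO$. Both homomorphisms map
$\mathfrak p$ into $(\sigma)$, so by continuity these functions agree
on $\widehat\cO$. In particular, they agree on the subring
$\kappa[[u_1,\dots,u_c]]$, which contains $\cO/t\cO$. On $\cO/t\cO$
they are equal to $v$ and $v'$, respectively. So $v'=v$. Q.E.D.

{\bf Proof of Theorem 4.} By Proposition 2 (ii), it is enough to show
that no prime $\ell$ divides all the numbers $\mu(w)$. Assume that
$\ell$ does. For a type $v$ choose $w$ as in Proposition 4. The formula
(\ref{spec}) takes the form
$$
\mu(w)=m(v)+\sum_{v'\prec v}n(v',w)\,m(v').
$$
As $\mu(w)$ is finite, all terms are finite and almost all vanish.
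Induction with respect to $\prec$ shows that $\ell$ divides $m(v)$ for
every $v$.

On the other hand, the condition (i) gives $(\cA/t\cA)[1/g]=C[s]$,
where $Z=\Spec C$. Let $L$ be the algebraic closure in $\overline F$ of
the fraction field of $C$, and let $v_0$ be the type of the limit curve
$B_0=L[s]$. For this curve $\Sigma=\{\infty\}$, so it contributes 1 to
$m(v_0)$.

Let $B'=L'[s']$ be any limit curve of type $v_0$. Since $g$ is a unit
of $C[s]$, we have $v_0(g)=0$, and so $g$ is a non-zero constant in
$B'$. Therefore $C[s]\subset B'$. The non-zero elements of $C$ have
degree 0 in $s'$, and $s$ has degree 1, whence $B'=B_0$. Thus
$m(v_0)=1$, a contradiction. Q.E.D.\vspace{0.3cm}

{\bf 6. Exclusion of the cylinder.} Let $(X,Y)$ be a pair over $K$ with
$Y\sim\sum d_iH_i$. For the moment we only assume that $d_i\geqslant1$
and that the $H_i$ are Cartier divisors with $|kH_i|$ base point free
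for some $k\geqslant 1$. All positive combinations of the $H_i$ are
then ample.

Let $Q^+$ be the total space of $\bigoplus\cO_X(H_i)$, with local fibre
coordinates $\rho_1,\dots,\rho_r$, and let
$Q=\{\rho_1\cdots\rho_r\neq 0\}$. A section $b$ of $\cO_X(\sum j_iH_i)$
is said to have degree $j=(j_1,\dots,j_r)$. We identify it with the
regular function $b\rho^{-j}$ on $Q$. Bases
$x_i=(x_{i0},\dots,x_{in_i})$ of the spaces $H^0(X,kH_i)$ give a finite
morphism
$$
Q^+\to\prod_{i=1}^r\big(\PP^{n_i+1}\setminus\{(1:0:\dots:0)\}\big)
$$
with the components $(\rho_i^k:x_i)$. Let $\overline Q$ be the
normalization in $K(Q)$ of the closure of its image in
$\prod\PP^{n_i+1}$, and $\widehat Q\subset\overline Q$ the preimage of
the affine space $V=\prod\A^{n_i+1}$. Then $Q^+$ and $Q$ are the open
subsets of $\overline Q$ and $\widehat Q$ on which all vectors $x_i$
are non-zero.

The set $\overline Q\setminus\widehat Q$ is the support of an ample
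divisor. So we can embed $\overline Q$ in some $\PP^n$ in such a way
that $\widehat Q=\overline Q\cap\A^n$.

If $b$ has degree $j$, then any valuation $\lambda$ of $K(Q)/K$
satisfies
$$
k\lambda(b)\geqslant\sum_i j_i\min_\alpha\lambda(x_{i\alpha}),
$$
as one sees by trivializing the bundles at the centre of $\lambda$ on
$X$. Hence a section with all $j_i\geqslant0$ is regular on
$\widehat Q$, and a section with all $j_i>0$ vanishes on
$\widehat Q\setminus Q$.

Let $f$ be the section of degree $d=(d_1,\dots,d_r)$ that defines $Y$,
and $Q_Y\subset Q$ its zero locus. Let $h=\sum h_j$ be a sum of
sections of degrees $j$ with $0\leqslant j_i<d_i$ for all $i$, such
that $h|_{Q_Y}\neq 0$. Define
$\overline\cX\subset\overline Q\times\A^1$ as the closure of the graph
of the rational function $t=-f/h$. The generic fibre $U$ of its affine
part has the function field $K(Q)$.

{\bf Proposition 5.} {\it If $Y$ contains a $(\sum a_iH_i)|_Y$-polar
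cylinder with all $a_i>0$, then $U$ is coprimely uniruled over $K(t)$.}

{\bf Proof.} We check the conditions of Theorem 4, taking an open set
$W$ with $W\cap\overline Q=Q^+$. Consider the hypersurface in
$Q^+\times\A^1$ given locally by the equation
$$
f+t\sum_jh_j\rho^{d-j}=0.
$$
It is irreducible, since the coefficient at $t$ does not vanish
identically on the irreducible divisor $\{f=0\}$. So its support is the
part of $\overline\cX$ over $W$. Its fibre over $t=0$ is the
non-singular variety $Q^+|_Y$. The coefficient at $t$ is divisible by
$\rho_1\cdots\rho_r$, so that the boundary is
$\{f=\rho_1\cdots\rho_r=0\}\times\A^1$. This gives (ii).

On a curve as in (iii), none of the vectors of polynomials $x_i(s)$ is
identically zero. So none of them tends to the origin as $s\to\infty$,
and the limit point lies in $Q^+$.

Finally, let $Y\setminus\{g=0\}\cong Z\times\A^1$ be the cylinder.
Replacing $g$ by a power, we extend it to $X$. As a function on
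$\widehat Q$ it vanishes outside $Q$. Therefore the scheme
$\{t=0,\ g\neq0\}$ is the restriction to $Z\times\A^1$ of the
${\mathbb G}_m^r$-torsor $Q_Y\to Y$. Since $Z$ is non-singular,
$\Pic(Z\times\A^1)=\Pic Z$, so this torsor comes from $Z$. This gives
(i). Q.E.D.

{\bf Proof of Theorem 3.} By Proposition 1 we may assume that there is
a cylinder. Take $r=1$, $H_1=Y$, $d_1=1$ and $h=-1$. Then $U=\{f=t\}$
projects isomorphically onto $(X\setminus Y)_{K(t)}$. Proposition 5
gives a curve through the generic point over an extension of $K(X)(t)$
of degree prime to $\ell$. That extension is the function field of a
finite \'etale cover of an open subset of $\A^1_{K(X)}$, over which the
curve is defined and non-constant. The fibre of the cover over a
rational point contains a point of degree prime to $\ell$, and this
point gives the required curve. Q.E.D.

{\bf Proof of Theorem 2.} Assume that there is a cylinder. We take
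$k=1$. Let $h$ be the polynomial of degree 2 on $V$ in which the
coefficients of all monomials of degrees 0, 1 and 2 are independent
variables, and let $K$ be the field they generate over $\CC$. This
choice of $h$ is allowed because all $d_i\geqslant 3$. By Proposition 5
with $\ell=2$, over an extension $E\supset K(Q)$ of odd degree there is
a non-constant polynomial curve in $\widehat Q$ that passes through the
generic point $\xi$ at $S=0$ and satisfies the equation $f+th=0$.

Set $k_0=\CC(Q)$, and let $z=x-x(\xi)$ be the coordinates on $V$
centred at the image of $\xi$. The finite morphism $Q\to V$ is
unramified at $\xi$. So in the formal neighbourhood of $\xi$ we can
write $f$ as a series $f^{(0)}+f^{(1)}(z)+f^{(2)}(z)+\cdots$ over
$k_0$, arranged by the degree in $z$, where $f^{(0)}\neq0$. Similarly,
$h=h^{(0)}+h^{(1)}(z)+h^{(2)}(z)$. Since $t=-f^{(0)}/h^{(0)}$, we get
$$
f+th=l(z)+q(z)+p(z),\qquad l=f^{(1)}+th^{(1)},\quad
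q=f^{(2)}+th^{(2)},
$$
where $p\in k_0[[z]]$ has order at least 3. The element $t$ and the
coefficients of $l$ and $q$ are algebraically independent generators of
$K(Q)$ over $k_0$. The image of our curve in $V$ is a non-zero vector
of polynomials $z(S)$ over $E$, with $z(0)=0$, and
\begin{equation}\label{curve}
l(z(S))+q(z(S))+p(z(S))=0\quad\text{in }E[[S]].
\end{equation}

Let $k_1$ be the field generated over $k_0$ by $t$ and the coefficients
of $q$. The form $q$ is anisotropic over $k_1$. Indeed, completing the
squares is a birational change of its coefficients, after which $q$ is
diagonal with independent variables as the entries; the leading
monomials of its summands cannot cancel.

The order of vanishing at the origin of the space of coefficients of
$l$ is a discrete valuation of $K(Q)/k_1$. Its residue field is purely
transcendental over $k_1$. As $[E:K(Q)]$ is odd, some extension of this
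valuation to $E$ has odd residue degree; let $k_2$ be its residue
field. Anisotropic forms remain anisotropic under purely transcendental
extensions and, by Springer's theorem \cite[Chapter VII]{Lam}, under
extensions of odd degree. So $q$ is anisotropic over $k_2$.

Adjoin to $E$ a suitable root of a uniformizer, which does not change
the residue field. We can then rescale $S$ so that $z(S)$ has integral
coefficients and a non-zero reduction $\bar z(S)$. The form $l$ reduces
to zero, and (\ref{curve}) becomes
$$
q(\bar z(S))+p(\bar z(S))=0.
$$
If $bS^j$, $j\geqslant1$, is the lowest term of $\bar z(S)$, then the
coefficient at $S^{2j}$ gives $q(b)=0$ with $b\neq0$. This contradicts
the anisotropy of $q$ over $k_2$. Q.E.D.\vspace{0.3cm}

{\bf 7. The group of automorphisms.} The first claim of Theorem 1
follows from Proposition 1 and Theorem 2. In particular,
$\Aut(X\setminus Y)=\Aut(X)_Y$. This is a linear algebraic group,
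because $Y$ is ample. To prove that it is finite, we have to exclude
the subgroups ${\mathbb G}_a$ and ${\mathbb G}_m$.

A subgroup ${\mathbb G}_a$ gives a non-zero locally nilpotent
derivation $\delta$ of the ring of functions on $X\setminus Y$. Choose
$a$ with $\delta a\neq0=\delta^2a$ and a non-constant $b$ with
$\delta b=0$; the latter exists since $\dim X\geqslant2$. The
automorphism $\exp(b^j\delta)$ takes $a$ to $a+b^j\delta a$. For large
$j$ it changes the order of the pole along $Y$, so it is non-trivial,
which is impossible.

Assume that ${\mathbb G}_m$ acts non-trivially on $Y$. By
Bia\l ynicki-Birula's theorem \cite{BB}, there is a component $Y_0$ of
the fixed locus whose attracting set is open, and that set is a Zariski
locally trivial $\A^j$-bundle over $Y_0$, $j\geqslant1$. Choose a
semi-invariant section $g$ of a high power of $\cO_Y(Y)$, such that
$Y_0\setminus\{g=0\}$ is non-empty and the bundle is trivial over it.
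The invariant affine set $Y\setminus\{g=0\}$ contains the limit of its
general point. So its ring of functions is non-negatively graded, it
contains the limits of all its points, and its fixed locus is
irreducible. It is therefore equal to
$(Y_0\setminus\{g=0\})\times\A^j$, contrary to Theorem 2.

Finally, let a subgroup ${\mathbb G}_m\subset\Aut(X)_Y$ fix $Y$
pointwise. Since $X$ is non-singular along $Y$, the closure $C$ of a
general orbit meets $Y$ transversally at one end. The other end is not
in $Y$, as a linearized ample line bundle has different weights at the
two ends. So $(Y\cdot C)=1$, whereas (\ref{deg}) implies that
$(Y\cdot C)\geqslant3$. Theorem 1 is proved.

\end{document}
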